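# Kitaev's Periodic Table in a Mobility Gap: Completeness of the Strong Invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Bellissard's noncommutative geometry of the quantum Hall effect, a Fermi projection in a mobility gap belongs to a Sobolev algebra, on which the Hall conductance is a locally constant integer. We prove the converse, in every dimension and in all ten symmetry classes. For any free ergodic model of disorder, two insulators whose kernels decay rapidly in the mean can be joined by a Sobolev-continuous path if and only if they have the same strong index. The phases are therefore given exactly by Kitaev's periodic table. In particular, the Hall conductance classifies the localized Fermi projections of random Landau Hamiltonians, while the weak Chern numbers are neither quantized nor stable in this topology.

*Keywords:* Landau Hamiltonian; mobility gap; Sobolev algebra; periodic table; K-theory

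## 1 Introduction

The plateaux of the *quantum Hall effect* occur because the Fermi level can cross a dense set of localized states without changing the Hall conductance. One then speaks of a *mobility gap*. In this regime the Fermi projection leaves the C\*-algebra of observables and does not move continuously in operator norm, so ordinary K-theory does not describe it. Bellissard, van Elst and Schulz-Baldes [BES] replaced the C\*-algebra by a *noncommutative Sobolev algebra*. There the Fermi projection does move continuously, and the Hall conductance is still a Fredholm index. Their theorem has been extended to the continuum [GKS2, BR] and to other dimensions and symmetry classes [PLB, PS, GS, KK].

These results say that insulators with different indices cannot be deformed into one another. They leave open whether the index is the *only* obstruction.

For the clean Landau Hamiltonian the answer can be read from the work of De Nittis and Sandoval [DS1, DS2]. The magnetic algebra underlying their spectral triple is isomorphic to the compact operators. Its projections are classified by the number of Landau levels they contain, and this number is the Hall conductance. The inclusion of random potentials is singled out in [DS1] as a remaining part of the program; see [BD] for the trace formulas. Here we solve the classification problem with disorder, in the mobility gap regime. The expected answer, for general dimension and symmetry, is the periodic table of [SRFL, Ki].

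Let $(\Omega,\mathbb P)$ be a standard probability space with a measure preserving action $T$ of $\mathbb Z^d$, $d\geq1$, which is **ergodic and essentially free**. Independent, identically distributed disorder is the basic example. Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$, and put $\mathfrak h=\ell^2(\mathbb N,\mathbb F)$. Denote by $\mathscr M$ the algebra of bounded measurable families $a=(a_\omega)$ of operators on $\ell^2(\mathbb Z^d,\mathfrak h)$ whose kernels are *covariant*:
$$a_\omega(x+v,x'+v)=a_{T_v\omega}(x,x').$$
The *Sobolev algebra* $\mathscr S$ consists of the $a\in\mathscr M$ for which all the seminorms
$$\|a\|_{N,p}:=\sum_{v\in\mathbb Z^d}\langle v\rangle^N\big(\mathbb E\,\|a(v,0)\|_{\rm HS}^p\big)^{1/p},\qquad N\geq0,\quad p\geq2, \tag{1.1}$$
are finite. Here $\langle v\rangle=(1+|v|^2)^{1/2}$. We give $\mathscr S$ the topology of these seminorms. **The operator norm is not one of them.**

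Fermi projections in a regime of Anderson localization belong to $\mathscr S$ [AG, GKS1]. Continuous models and constant magnetic fields fit into the same setting (Section 2.5).

Symmetries are encoded as in [Ki]. Fix $n\geq0$ and a finite-dimensional Hilbert space $V$ over $\mathbb F$ with $n+2$ anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_n,J_0,J_0'$. The classes A and AIII are $\mathbb F=\mathbb C$ with $n=0,1$. The classes AI, BDI, D, DIII, AII, CII, C, CI are $\mathbb F=\mathbb R$ with $n=0,\dots,7$.

An *insulator* is a covariant self-adjoint unitary $J$ on $V^m\otimes\ell^2(\mathbb Z^d,\mathfrak h)$, for some $m$, which anticommutes with $\gamma_1,\dots,\gamma_n$ and satisfies
$$J-J_0\in{\rm End}(V^m)\otimes\mathscr S .$$
One should think of $J$ as the sign of $H-E_F$, and of $J_0$ as an atomic limit. Two insulators are in the same *phase* if, after adding copies of $J_0$, they are joined by a path of insulators that is continuous for the seminorms (1.1).

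Write $G_q:=K_q(\mathbb F)$. These groups are $\mathbb Z,0$ with period two over $\mathbb C$, and $\mathbb Z,\mathbb Z_2,\mathbb Z_2,0,\mathbb Z,0,0,0$ with period eight over $\mathbb R$. Pairing with the Dirac operator gives the *strong index* ${\rm Ind}(J)\in G_{n-d}$, recalled in Section 2.4.

**Theorem 1.1** (periodic table). *For every $d\geq1$ and every symmetry class, the strong index is a bijection from the set of phases onto $G_{n-d}$. In particular, every phase contains a translation invariant insulator.*

For Fermi projections no bands have to be added.

**Theorem 1.2** (completeness of the Hall conductance). *Let $\mathbb F=\mathbb C$. Two projections of $\mathscr S$ are joined by a continuous path of projections of $\mathscr S$ if and only if they have the same strong index. The same holds on $L^2(\mathbb R^d)$ in any constant magnetic field.*

*In particular, consider a random Landau Hamiltonian as in [GKS1], with Fermi energy in the region of dynamical localization and Hall conductance $k\geq0$. Its Fermi projection is joined by such a path to the sum of the first $k$ Landau projections.*

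Periodic insulators also carry *weak* invariants, such as the Hall conductance of a three-dimensional crystal. They make sense on Sobolev algebras, where they are computed by real-valued indices [PS, SS]. Let $\tau(a)=\mathbb E\,{\rm Tr}\,a(0,0)$ be the trace per unit volume and let $\nabla_j=-{\rm i}[x_j,\cdot\,]$.

**Theorem 1.3** (weak invariants). *Let $\mathbb F=\mathbb C$ and $d\geq3$. The weak Chern number*
$$\theta(P)=2\pi{\rm i}\,\tau\big(P[\nabla_1P,\nabla_2P]\big)$$
*takes every real value on the path component of the zero projection.*

The closest earlier results concern *spectral* gaps. Kubota [Ku] and Ewert and Meyer [EM] obtained the periodic table as the K-theory of a Roe algebra, in which the weak invariants vanish. Chung and Shapiro have studied it at the level of path components, beginning with [CS]. Bols [Bo] showed that gapped planar lattice insulators with zero Chern number have localized Wannier bases. These works use the operator norm or uniform locality, and their deformations need not be covariant. In a mobility gap, Shapiro [Sh] constructed a topology on Hamiltonians for which the Chern number is continuous. We know of no earlier completeness theorem in a mobility gap for $d\geq2$.

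The proof of Theorem 1.1 has two parts. The first converts a large random hopping range into a large random number of orbitals per site, by shearing a Toeplitz extension. It adapts the Toeplitz proof of Bott periodicity [Cu] and Kasparov's dual Dirac method [Kas]. The second removes the weak invariants. These are described by stationary integer cocycles, which we deform to zero by scaling and rounding. This part relies on the cohomological triviality of hyperfinite equivalence relations, due to Feldman and Moore [FM].

**What remains open?** We treat kernels with rapid decay, which is what localization theory provides, and not the critical Sobolev space of [BES]. Along our paths the number of orbitals used at a site may be unbounded, although all its moments are bounded. Finally, as in [BES, PS], operators depend measurably on the disorder, and the paths in Theorem 1.3 use this freedom to create long-range correlations. Weak phases are expected to survive if only local functions of independent disorder are allowed [RKS]. That is a different classification problem, which we do not address.

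### Structure of the paper

Section 2 relates phases to the K-theory of an auxiliary C\*-algebra and recalls the strong index. Section 3 reduces the problem to operators of bounded range. Section 4 deforms the weak invariants, and Section 5 proves the three theorems. Two technical lemmas are proved in Appendices A and B.

## 2 Background material

### 2.1 The Sobolev algebra

Hölder's inequality gives $\|ab\|_{N,p}\leq2^N\|a\|_{N,2p}\|b\|_{N,2p}$. Hence $\mathscr S$ is a \*-algebra with continuous product. On a set where $\|a(v,0)\|_{\rm HS}$ is uniformly bounded, interpolation shows that its topology is that of the usual Sobolev norms $\|\nabla^\alpha a\|_{L^2(\tau)}$. The next lemma is proved in Appendix A.

**Lemma 2.1.** *Let $h_0$ be a self-adjoint unitary on a finite-dimensional space $W$. Let $h^t$, $t\in[0,1]$, be self-adjoint, with $\frac12\leq|h^t|\leq2$. If $h^t-h_0$ is a continuous path in ${\rm End}(W)\otimes\mathscr S$, then so is ${\rm sgn}(h^t)-h_0$.*

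### 2.2 Tempered operators

A random variable is *tempered* if all its moments are finite. For a function $R$ on $\Omega$ we write $R_x=R\circ T_x$. If $R,R'\geq0$ are tempered, then so is
$$Y:=\max\{R'_v:\ |v|\leq\max(R_0,R_v)\}. \tag{2.1}$$
Indeed, the Cauchy–Schwarz inequality gives
$$\mathbb E\,Y^p\leq\big(\mathbb E\,R'^{\,2p}\big)^{1/2}\sum_v\big(2\,\mathbb P(R\geq|v|)\big)^{1/2}.$$

We call $a\in\mathscr M$ *tempered* if there are a tempered variable $R$ and a random projection $e$ on $\mathfrak h$, of rank at most $R$, such that
$$a(x,x')=e_x\,a(x,x')\,e_{x'},\qquad a(x,x')=0\ \text{ if }\ |x-x'|>R_x .$$
By (2.1), the tempered operators form a \*-algebra $\mathscr A_0$. Let $\mathscr A$ be its norm closure.

**Lemma 2.2.** $\mathscr A_0\subset\mathscr S\subset\mathscr A$.

*Proof.* The first inclusion follows from $\|a(0,v)\|_{\rm HS}\leq\|a\|R^{1/2}\mathbf 1_{|v|\leq R}$.

Let $a\in\mathscr S$. The variable
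$$Z=\sum_v\langle v\rangle^{d+2}\big(\|a(v,0)\|_{\rm HS}+\|a(0,v)\|_{\rm HS}\big)$$
is tempered. Discard from every block $a(x,x')$ the singular values not exceeding $\varepsilon\langle x-x'\rangle^{-d-1}$. By the Schur test, this changes $a$ by $O(\varepsilon)$ in norm. The blocks at $(v,0)$ and $(0,v)$ survive only if $\langle v\rangle<Z/\varepsilon$, and the sum of all their ranks is at most $Z^2/\varepsilon^2$. The new operator is therefore tempered. ∎

We also need an algebra of paths. A family $(f^t)_{t\in[0,1]}$ of measurable functions on $\Omega$ is *Hamming continuous* if $\mathbb P(f^s\neq f^t)\to0$ as $s\to t$. Any Borel function of finitely many Hamming continuous families is again Hamming continuous.

Let $\mathscr A_0[0,1]$ consist of the norm-bounded families $(a^t)$ in $\mathscr A_0$ such that:

1. each $a^t(v,0)$ is continuous in $t$ in probability;
2. the $R^t$ can be chosen with every moment bounded uniformly in $t$;
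3. the $e^t$ can be chosen Hamming continuous.

This is a \*-algebra, again by (2.1). Its elements are continuous paths in $\mathscr S$, by uniform integrability. Let $\mathscr A[0,1]$ be its completion for the norm $\sup_t\|a^t\|$. It has evaluation homomorphisms ${\rm ev}_t$ onto $\mathscr A$.

### 2.3 Phases and K-theory

We use the Karoubi–Van Daele description of K-theory [Kar, VD, Ke]. For a C\*-algebra $A$ over $\mathbb F$, the group $K_n(A)$ is the set of norm-homotopy classes of self-adjoint unitaries $J\in J_0+{\rm End}(V^m)\otimes A$ that anticommute with the $\gamma_i$. Here $J$ is identified with $J\oplus J_0$, and addition is the direct sum. Conjugation by an isometry of the multiplier algebra acts trivially on $K_n(A)$. The K-theoretic results quoted below extend to non-separable algebras by inductive limits.

Define the subgroup
$$\mathcal N:=\{{\rm ev}_1z-{\rm ev}_0z:\ z\in K_n(\mathscr A[0,1])\}\subset K_n(\mathscr A).$$

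**Proposition 2.3.** *There is a surjection $\kappa$ from $K_n(\mathscr A)/\mathcal N$ onto the set of phases which sends the class of each insulator to its phase.*

*Proof.* Let $J$ represent a class in $K_n(\mathscr A)$. Call $h$ an *approximant* of $J$ if it is self-adjoint, anticommutes with the $\gamma_i$, and satisfies
$$h-J_0\in{\rm End}(V^m)\otimes\mathscr S,\qquad\|h-J\|<\tfrac14.$$
Approximants exist: use the density of $\mathscr A_0$ and the contractions $h\mapsto\frac12(h-\gamma_ih\gamma_i)$. By Lemma 2.1, ${\rm sgn}(h)$ is an insulator. Let $\kappa(J)$ be its phase.

If $\|J-J'\|<\frac14$, the segment joining approximants of $J$ and $J'$ stays within $\frac12$ of $J$. By Lemma 2.1, $\kappa(J)$ is well defined and depends only on the K-theory class. An insulator defines a class by Lemma 2.2 and is its own approximant, so $\kappa$ is onto.

Choosing an approximant with entries in $\mathscr A_0[0,1]$ shows that $\kappa({\rm ev}_0z)=\kappa({\rm ev}_1z)$ for every $z\in K_n(\mathscr A[0,1])$. By adding the class of a constant path to $z$, we can prescribe ${\rm ev}_0z$ without changing ${\rm ev}_1z-{\rm ev}_0z$. So $\kappa$ is constant on the cosets of $\mathcal N$. ∎

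### 2.4 The strong index

The results of this subsection are essentially known [BES, PS, GS, KK, BKR]. We give the argument in the form that we need.

Let $F=\langle x\rangle^{-1}\sum_jx_j\Gamma_j$ be the Dirac phase, where the $\Gamma_j$ are Clifford generators on an auxiliary graded space. Let $\mathscr Q$ be the C\*-algebra of operators $b$ on $\ell^2(\mathbb Z^d,\mathfrak h)$ for which
$$[F,b],\qquad b\langle x\rangle^{-1},\qquad\langle x\rangle^{-1}b$$
are compact. Let $\rho(b)$ be the sum of the norms of these three operators.

The operator $F$ defines a Fredholm module of degree $d$ over $\mathscr Q$, and hence a homomorphism ${\rm ind}:K_n(\mathscr Q)\to G_{n-d}$. On translation invariant operators this is the usual strong invariant $K_n(C^*(\mathbb Z^d))\to G_{n-d}$, which is onto by Bott periodicity [BKR, EM].

**Proposition 2.4.** *For every insulator $J$, the index ${\rm ind}(J_\omega)$ is almost surely defined and equal to a constant ${\rm Ind}(J)$. This constant is additive, depends only on the phase, and takes every value of $G_{n-d}$ on translation invariant insulators.*

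*Proof.* Let $a\in\mathscr S$. Since $\|F(x)-F(x')\|\leq2|x-x'|/\langle x\rangle$, the $v$-th diagonal of each of the three operators in $\rho(a_\omega)$ is a weighted shift. Its blocks are compact, of norm at most $C\langle v\rangle\langle x\rangle^{-1}\|a_\omega(x+v,x)\|$. Bound the supremum over $x$ by the $\ell^{d+1}$-norm and sum over $v$. This shows that $a_\omega\in\mathscr Q$ almost surely, and that
$$\mathbb E\,\rho(a_\omega)\leq C\|a\|_{1,d+1}. \tag{2.2}$$

Next, ${\rm ind}$ is locally constant for the metric defined by $\rho$. To see this, consider the bounded families $(b_k)_{k\in\mathbb N\cup\{\infty\}}$ in $\mathscr Q$ with $\rho(b_k-b_\infty)\to0$. They form a C\*-algebra, and $F$ defines a Kasparov module from it to $C(\mathbb N\cup\{\infty\})$. The resulting index is a locally constant function of $k$.

The metric is separable, so ${\rm ind}(J_\omega)$ is measurable in $\omega$. A translation changes $F$ by a function vanishing at infinity, which does not affect the index. Ergodicity now gives the constant ${\rm Ind}(J)$.

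If $J^k\to J$ for the seminorms (1.1), then by (2.2) a subsequence converges almost surely for $\rho$. Thus ${\rm Ind}$ is locally constant. Additivity and surjectivity follow from the corresponding properties of ${\rm ind}$. ∎

It remains to show that $K_n(\mathscr A)/\mathcal N$ is no larger than $G_{n-d}$.

### 2.5 Continuous models in a magnetic field

Let $U_v$, $v\in\mathbb Z^d$, be the magnetic translations on $L^2(\mathbb R^d)$, so that $U_vU_w=\sigma(v,w)U_{v+w}$. A family is covariant if $a_{T_v\omega}=U_v^*a_\omega U_v$. Define the Sobolev algebra by (1.1), with $a(v,0)$ replaced by the block of $a$ between the unit cubes at $v$ and $0$.

By Lemma B.1, the cocycle $\sigma$ is a measurable coboundary. That is, there are unimodular functions $\lambda_v$ on $\Omega$ with
$$\sigma(v,w)\,\lambda_v(\omega)\,\lambda_w(T_v\omega)=\lambda_{v+w}(\omega).$$
Identify $\mathfrak h$ with $L^2([0,1)^d)$ and define unitaries $\ell^2(\mathbb Z^d,\mathfrak h)\to L^2(\mathbb R^d)$ by
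$$\delta_x\otimes\varphi\longmapsto\lambda_x(\omega)U_x\varphi.$$
They intertwine the two notions of covariance and preserve (1.1). They also intertwine the lattice and continuum Dirac phases, up to a function vanishing at infinity, so they preserve the index. It is therefore enough to work on the lattice with no magnetic field.

## 3 Reduction to operators of bounded range

For $0\leq j\leq d$, consider the tempered operators whose range in the directions $x_1,\dots,x_j$ is bounded by a non-random constant. Let $\mathscr A^j$ be their norm closure. Then
$$\mathscr A=\mathscr A^0\supset\mathscr A^1\supset\dots\supset\mathscr A^d.$$

**Proposition 3.1.** *The map $K_n(\mathscr A^d)\to K_n(\mathscr A)/\mathcal N$ is onto.*

*Proof.* Fix $j\geq1$ and put $A=\mathscr A^{j-1}$. We show that every $b\in K_n(A)$ is congruent modulo $\mathcal N$ to a class coming from $\mathscr A^j$. Applying this for $j=1,\dots,d$ proves the proposition.

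*Step 1: an auxiliary coordinate.* Replace $\mathfrak h$ by $\mathfrak h\otimes\ell^2(\mathbb Z)$ and call the new internal coordinate $y$. A unitary $\mathfrak h\otimes\ell^2(\mathbb Z)\to\mathfrak h$ identifies the new algebras $\mathscr A^i$ and $\mathscr A[0,1]$ with the old ones. The embedding $a\mapsto a\otimes|\delta_0\rangle\langle\delta_0|$ then becomes conjugation by a constant on-site isometry, and so acts trivially on K-theory.

Call an operator *$y$-tempered* if it is tempered with a support projection of the form $e\otimes\mathbf 1_{|y|\leq R}$. We use three C\*-algebras.

- $\mathscr L\subset\mathscr A$ is the closure of the $y$-tempered operators.
- $\widetilde{\mathscr L}\subset\mathscr A[0,1]$ is the closure of the families in $\mathscr A_0[0,1]$ that are $y$-tempered with $e$ and $R$ independent of the parameter.
- $\mathscr J\subset\mathscr L$ is the closure of the $y$-tempered operators whose range is bounded in each of the variables $x_1,\dots,x_{j-1}$ and $x_j+y$.

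Let $S$ be the algebra of continuous functions on $[-\pi,\pi]$ that vanish at the endpoints. For $\mathbb F=\mathbb R$ these are complex-valued functions with $f(-k)=\overline{f(k)}$. It acts on $\ell^2(\mathbb Z)$ by convolution with
$$\hat f(r)=\frac1{2\pi}\int f(k)e^{{\rm i}kr}\,dk.$$
Compression by $\chi=\mathbf 1_{y\geq0}$ gives the reduced Toeplitz extension $0\to\mathbb K\to\mathcal T_0\to S\to0$. Since $K_*(A\otimes\mathcal T_0)=0$ [Cu, Sc], its boundary map
$$\partial_{\mathcal T}:K_{n+1}(A\otimes S)\longrightarrow K_n(A)$$
is an isomorphism.

*Step 2: a family of extensions.* For tempered $a\in A$, a Schwartz function $g:\mathbb R\to\mathbb F$, and $s\in[0,1]$, consider the covariant kernel
$$\Pi_s(a,g)(x,y;x',y'):=a(x,x')\,g\big(y-y'+s(x_j-x_j')\big). \tag{3.1}$$
Write $g=\hat G$ and $\alpha_k(a)=e^{{\rm i}kx_j}ae^{-{\rm i}kx_j}$. After Fourier transformation in $y$, the operator (3.1) acts at $k\in(-\pi,\pi)$ as
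$$\sum_{l\in\mathbb Z}G(k+2\pi l)\,\alpha_{s(k+2\pi l)}(a).$$
This formula has two consequences.

First, $\Pi_s(a,g)$ is norm continuous in $g$ for the Schwartz topology, uniformly in $s$.

Second, for smooth $f\in S$ with support in $(-\pi,\pi)$, the operator $\Pi_s(a,\hat f)$ is the value at $a\otimes f$ of the \*-homomorphism
$$\pi_s(a\otimes f):=\int^\oplus f(k)\,\alpha_{sk}(a)\,dk$$
defined on $A\otimes S$.

Suppose now that $g$ has compact support. Then (3.1) is continuous in $s$, and it vanishes unless $|x-x'|\leq R_x$ and $|y-y'|\leq R_x+C$. By (2.1), the family $(\Pi_s(a,g))_s$ multiplies $\widetilde{\mathscr L}$ into itself on both sides. Its commutator with $\chi$ is supported where $|y|,|y'|\leq R_x+C$, and hence belongs to $\widetilde{\mathscr L}$.

By approximation, both statements hold for $(\pi_s(u))_s$ and every $u\in A\otimes S$. The projection $\chi$ also multiplies $\widetilde{\mathscr L}$ into itself. Therefore $u\mapsto(\chi\pi_s(u)\chi)_s$ is multiplicative modulo $\widetilde{\mathscr L}$. It defines an extension of $A\otimes S$ by $\widetilde{\mathscr L}$, with a boundary map $\partial$. Put
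$$z:=\partial\,\partial_{\mathcal T}^{-1}b\in K_n(\widetilde{\mathscr L}).$$

*Step 3: the two endpoints.* At $s=0$ we have $\pi_0(a\otimes f)=a\otimes f$. The Toeplitz extension tensored with $A$ thus maps into our extension. By naturality of the boundary map, ${\rm ev}_0z=b$ in $K_n(\mathscr A)$.

At $s=1$, and for compactly supported $g$, the kernel (3.1) has bounded range in $x_j+y$. It also inherits from $a$ a bounded range in $x_1,\dots,x_{j-1}$. So the operators $\pi_1(u)$ multiply $\mathscr J$ into itself and commute with $\chi$ modulo $\mathscr J$. By naturality again, ${\rm ev}_1z\in K_n(\mathscr L)$ comes from $K_n(\mathscr J)$.

Finally, let $W$ be the unitary induced by the shear
$$(x_1,\dots,x_j,\dots,x_d,y)\longmapsto(x_1,\dots,x_j+y,\dots,x_d,y).$$
It commutes with the translations in $x$. On the support of a $y$-tempered operator it moves sites by a tempered distance. By (2.1), $W$ is a multiplier of $\mathscr L$, so conjugation by $W$ acts trivially on $K_n(\mathscr L)$. Moreover $W\mathscr JW^*\subset\mathscr A^j$.

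Hence ${\rm ev}_1z$ comes from $K_n(\mathscr A^j)$, and ${\rm ev}_1z-b\in\mathcal N$. ∎

## 4 Deformation of the weak invariants

### 4.1 The on-site algebras

Let $\mathscr D$ be the norm closure of the bounded random operators on $\mathfrak h$ with tempered rank. Then
$$\mathscr A^d=\mathscr D\rtimes\mathbb Z^d .$$
Consider the norm-bounded, Hamming continuous paths of such operators which vanish at $t=0$ and whose ranks have moments bounded uniformly in $t$. Let $\mathscr P$ be their closure.

There is a natural homomorphism $\mathscr P\rtimes\mathbb Z^d\to\mathscr A[0,1]$, and ${\rm ev}_0$ vanishes on its image. Consequently,
$${\rm ev}_1\big(K_n(\mathscr P\rtimes\mathbb Z^d)\big)\ \text{ is mapped into }\ \mathcal N. \tag{4.1}$$

Let $G$ be one of $0,\mathbb Z_2,\mathbb Z,\mathbb R,\mathbb R/\mathbb Z$. We introduce two $\mathbb Z^d$-modules.

- $M(G)$ is the group of measurable functions $\Omega\to G$.
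- $PM(G)$ is the group of Hamming continuous paths in $M(G)$ that start at $0$.

When $G=\mathbb Z$ or $\mathbb R$, we require in addition that the functions be tempered, and that along a path every moment be bounded.

**Lemma 4.1.** *Taking the K-theory class pointwise gives equivariant isomorphisms*
$$K_q(\mathscr D)\cong M(G_q),\qquad K_q(\mathscr P)\cong PM(G_q).$$

*Proof.* By approximation and pointwise functional calculus, every class has a representative $J$ with entries in the dense subalgebra. When $G_q=\mathbb Z$, its pointwise class is bounded by a constant times the rank of $J-J_0$. So the maps are well defined. They are onto, because each $g\in G_q$ has a representative of rank $O(|g|)$, namely a direct sum of copies of a generator or of its negative.

Suppose that the pointwise class of $J$ is zero. We construct a finite-rank skew-adjoint operator $X$ which commutes with the $\gamma_i$, anticommutes with $J_0$, and satisfies
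$$J=J_0e^X,\qquad\|X\|\leq\pi.$$
On the orthogonal complement of $E=\ker(J+J_0)$, take the principal logarithm of $J_0J$. The class of $J$ is then that of the Clifford module $E$. By the Atiyah–Bott–Shapiro description of $G_q$ [ABS, Kar], it vanishes exactly when $E$ carries a self-adjoint unitary $J_1$ anticommuting with $J_0$ and the $\gamma_i$. On $E$, take $X=\pi J_0J_1$.

Choose $X$ as a Borel function of $J$. This preserves Hamming continuity, and the rank of $X$ is at most that of $J-J_0$. Then $\vartheta\mapsto J_0e^{\vartheta X}$, $\vartheta\in[0,1]$, is a norm-Lipschitz homotopy from $J_0$ to $J$ inside the algebra. This proves injectivity. ∎

### 4.2 Measurable cohomology

The action is free. Hence a homogeneous $k$-cochain of $\mathbb Z^d$, with values in measurable functions, is the same as a measurable function $c(\omega_0,\dots,\omega_k)$ of $k+1$ points in one orbit.

The orbit relation is hyperfinite [OW]. Up to a null set, it is thus an increasing union of Borel equivalence relations $\mathcal R_m$ with finite classes, where $\mathcal R_0$ is equality. After passing to a subsequence we may assume that
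$$\mathbb P\big((\omega,T_v\omega)\notin\mathcal R_m\big)\leq2^{-m}\qquad\text{for }|v|\leq m. \tag{4.2}$$
Let $b_m(\omega)$ be a Borel choice of a base point in the $\mathcal R_m$-class of $\omega$. The measure $\mathbb P$ has no atoms, so we can also fix a random variable $U$ that is uniformly distributed on $[0,1)$.

**Lemma 4.2.** *For $l\geq3$, the group $H^l(\mathbb Z^d,PM(\mathbb Z_2))$ vanishes, and the map*
$$H^l(\mathbb Z^d,PM(\mathbb Z))\longrightarrow H^l(\mathbb Z^d,PM(\mathbb R))$$
*is injective.*

*Proof.* The primitive given by Lemma B.1 preserves Hamming continuity. Hence $H^k(\mathbb Z^d,PM(G))=0$ for $k\geq2$ when $G=\mathbb Z_2$ or $\mathbb R/\mathbb Z$, since no moment condition is imposed for these groups.

Lifting $\mathbb R/\mathbb Z$ to $[0,1)$ shows that
$$0\to PM(\mathbb Z)\to PM(\mathbb R)\to PM(\mathbb R/\mathbb Z)\to0$$
is exact. The long exact sequence in cohomology gives the injectivity. ∎

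**Lemma 4.3.** *For $G=\mathbb Z$ or $\mathbb Z_2$ and $k\geq1$, the map*
$${\rm ev}_1:H^k(\mathbb Z^d,PM(G))\longrightarrow H^k(\mathbb Z^d,M(G))$$
*is onto.*

*Proof.* For $u\in[0,1)$ define
$$r_t(g,u)=\lfloor tg+u\rfloor\quad\text{if }G=\mathbb Z,\qquad r_t(g,u)=g\,\mathbf 1_{u<t}\quad\text{if }G=\mathbb Z_2.$$
Then $r_0(g,u)=0$ and $r_1(g,u)=g$. Suppose that $g$ is any $G$-valued random variable and that the law of $u$ has no atoms. Since $G$ is countable, $t\mapsto r_t(g,u)$ is then Hamming continuous.

Let $c$ be a $k$-cocycle with values in $M(G)$.

*Case $k\geq2$.* By Lemma B.1, $c=\delta\beta$ for a measurable $G$-valued cochain $\beta$, which need not be tempered. Put
$$c^t:=\delta\beta^t,\qquad\beta^t(\omega_0,\dots,\omega_{k-1}):=r_t\big(\beta(\omega_0,\dots,\omega_{k-1}),U(\omega_0)\big).$$
This is a Hamming continuous path of cocycles from $0$ to $c$. For $G=\mathbb Z$ we have $|c^t-tc|\leq k+1$, which gives the required moment bounds.

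*Case $k=1$.* Put
$$\phi_m^t(\omega):=r_t\big(c(b_m\omega,b_{m+1}\omega),U(b_m\omega)\big),$$
$$c^t(\omega,\omega'):=\sum_{m\geq0}\big(\phi_m^t(\omega)-\phi_m^t(\omega')\big).$$
Let $\nu=\nu(\omega,\omega')$ be the least $m$ with $(\omega,\omega')\in\mathcal R_m$. The terms with $m\geq\nu$ vanish, so $c^t$ is a well-defined cocycle. It is Hamming continuous, because $U\circ b_m$ has no atoms.

Clearly $c^0=0$. At $t=1$ the sum telescopes:
$$c^1(\omega,\omega')=c(\omega,b_\nu\omega)-c(\omega',b_\nu\omega)=c(\omega,\omega').$$
For $G=\mathbb Z$, the same telescoping gives $|c^t-tc|\leq2\nu$. By (4.2), $\nu(\omega,T_v\omega)$ is tempered for every $v$. ∎

### 4.3 From cocycles to K-theory

Let $D$ be a C\*-algebra with an action of $\mathbb Z^d$, and let $X_k$ be the $k$-skeleton of the standard cubical decomposition of $\mathbb R^d$. Denote by $\mathscr B_k(D)$ the algebra of continuous equivariant maps $X_k\to D$. Morita equivalence and the Connes–Thom isomorphism, over either field [Co, Kas, Sc], give an isomorphism natural in $D$:
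$$K_n(D\rtimes\mathbb Z^d)\cong K_{n-d}(\mathscr B_d(D)). \tag{4.3}$$

The kernel of the restriction $\mathscr B_l(D)\to\mathscr B_{l-1}(D)$ is a sum of copies of $C_0(\mathbb R^l)\otimes D$, one for each orbit of $l$-cells. The boundary map $\partial$ of this extension assigns to a class on $X_{l-1}$ its *obstruction cocycle*, a cellular $l$-cocycle with values in $K_*(D)$. These extensions give the natural spectral sequence
$$E_2^{k,q}=H^k(\mathbb Z^d,K_q(D))\ \Longrightarrow\ K_{q-k}(\mathscr B_d(D)). \tag{4.4}$$
The values of its differentials are represented by obstruction cocycles.

**Lemma 4.4.** *For $D=\mathscr P$, every element of $E_2^{k,q}$ with $k\geq1$ is a permanent cycle.*

*Proof.* A differential $d_r$ with $r\geq2$ raises the degree from $k$ to $l=k+r\geq3$. So it suffices to show that $\partial z$ is a coboundary whenever $l\geq3$ and $z\in K_*(\mathscr B_{l-1}(\mathscr P))$.

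By Lemma 4.1, the coefficients of $\partial z$ lie in $PM(G)$ with $G=0$, $\mathbb Z_2$ or $\mathbb Z$. The first case is trivial, and the second follows from Lemma 4.2.

Let $G=\mathbb Z$. By Lemma 4.2, it is enough to find a primitive of $\partial z$ with values in $PM(\mathbb R)$. Complexification multiplies the coefficients by $1$ or $2$, so we may assume $\mathbb F=\mathbb C$.

Represent $z$ by a projection or a unitary $p$ over the unitization. Approximate $p$ by an equivariant piecewise multilinear function on a fine grid, with values in the dense subalgebra of $\mathscr P$, and then apply functional calculus. We may thus assume the following on each cell:

- $p$ is piecewise smooth, with derivatives bounded uniformly in $(t,\omega)$;
- $p$ differs from a constant only on a subspace whose dimension has moments bounded uniformly in $t$;
- $p$ is a Borel function of finitely many Hamming continuous families.

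For an $(l-1)$-cell $\varsigma$, integrate the Chern character form pointwise in $(t,\omega)$:
$$\zeta(\varsigma):=\int_\varsigma{\rm ch}(p).$$
By the three properties above, $\zeta$ is an equivariant cochain with values in $PM(\mathbb R)$.

Let $\varsigma'$ be an $l$-cell. The integer $(\partial z)(\varsigma')$ is the class of $p$ in the reduced K-theory of the sphere $\partial\varsigma'$. Up to a universal sign, this class equals
$$\int_{\partial\varsigma'}{\rm ch}(p)=(\delta\zeta)(\varsigma').$$
Thus $\partial z=\pm\delta\zeta$. ∎

**Proposition 4.5.** *The cokernel of ${\rm ev}_1:K_n(\mathscr P\rtimes\mathbb Z^d)\to K_n(\mathscr D\rtimes\mathbb Z^d)$ is a quotient of a subgroup of $G_{n-d}$.*

*Proof.* By (4.3), we may work in $K_{n-d}(\mathscr B_d(\mathscr D))$. Let $\mathcal F^k$ be the subgroup of classes that vanish on $X_{k-1}$. In particular $\mathcal F^{d+1}=0$.

Let $z\in\mathcal F^k$ with $k\geq1$. Its image in $\mathcal F^k/\mathcal F^{k+1}$ is represented by an element of $H^k(\mathbb Z^d,K_*(\mathscr D))$. By Lemmas 4.1 and 4.3, this element lifts to $H^k(\mathbb Z^d,K_*(\mathscr P))$. By Lemma 4.4, the lift is the leading term of a class $\tilde z\in K_{n-d}(\mathscr B_d(\mathscr P))$. Naturality of (4.4) gives
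$$z-{\rm ev}_1\tilde z\in\mathcal F^{k+1}.$$
Iterating, we find that $\mathcal F^1$ lies in the image of ${\rm ev}_1$.

The quotient of the whole group by $\mathcal F^1$ embeds in $H^0(\mathbb Z^d,M(G_{n-d}))$. By ergodicity, this is $G_{n-d}$. ∎

## 5 Proofs of the main results

*Proof of Theorem 1.1.* By Proposition 3.1, statement (4.1) and Proposition 4.5, the group $K_n(\mathscr A)/\mathcal N$ is a quotient of a subgroup of $G_{n-d}$. By Propositions 2.3 and 2.4, the composition
$$K_n(\mathscr A)/\mathcal N\ \xrightarrow{\ \kappa\ }\ \{\text{phases}\}\ \xrightarrow{\ {\rm Ind}\ }\ G_{n-d}$$
is a surjective homomorphism. Since $G_{n-d}$ is $0$, $\mathbb Z_2$ or $\mathbb Z$, it must be an isomorphism. As $\kappa$ is onto, ${\rm Ind}$ is a bijection. The last assertion follows from Proposition 2.4. ∎

*Proof of Theorem 1.2.* The index is constant along paths by Proposition 2.4. For the converse, let $\mathcal V$ be the monoid of path components of projections in $\bigcup_mM_m(\mathscr S)$, under direct sum. Apply the argument of Proposition 2.3 to $1-2P$. It assigns an element of $\mathcal V$ to each projection $P$ over $\mathscr A$, and this element depends only on the Murray–von Neumann class of $P$.

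An on-site projection $e$ of tempered rank is trivial in $\mathcal V$, because $t\mapsto e\,\mathbf 1_{U<t}$ is a continuous path from $0$ to $e$. Such projections form an approximate unit of $\mathscr A$. Every projection over $\mathscr A$ is therefore equivalent to a subprojection of one of them, and its complement there provides an inverse. So $\mathcal V$ is a group, and we obtain a homomorphism $K_0(\mathscr A)\to\mathcal V$.

The algebra $\mathscr A[0,1]$ also has an approximate unit of projections, namely the families $(e^t)$. Its $K_0$-group is thus generated by projections. By Lemma 2.1, the homomorphism to $\mathcal V$ vanishes on $\mathcal N$. The proof of Theorem 1.1 now shows that projections $P,P'\in\mathscr S$ with equal indices are joined by a path in some $M_m(\mathscr S)$.

Conjugate this path by an on-site unitary $\mathfrak h^m\to\mathfrak h$. Its endpoints become $wPw^*$ and $wP'w^*$, where $w$ is an isometry of $\mathfrak h$. Join $w$ to the identity by a strongly continuous path of isometries $w_s$. By dominated convergence, $w_sPw_s^*$ and $w_sP'w_s^*$ are continuous in $\mathscr S$. This proves the first statement, and Section 2.5 transfers it to the continuum.

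For a random Landau Hamiltonian, the blocks of the Fermi projection have uniformly bounded Hilbert–Schmidt norms, by the diamagnetic heat kernel bound. In the region of dynamical localization, [GKS1, property DFP] gives
$$\mathbb E\,\|P(v,0)\|_{\rm HS}^2\leq C\,e^{-|v|^{1/2}} .$$
Hence $P$ belongs to the Sobolev algebra. Up to a fixed sign, its index is the Hall conductance [GKS2]. Each Landau projection has Hall conductance one [BES], and the last statement follows. ∎

*Proof of Theorem 1.3.* Given $k\in\mathbb Z$, choose a smooth matrix-valued projection on the Brillouin torus which depends only on the first two momenta and has $\theta=k$. It defines a translation invariant projection $P\in\mathscr S$.

Its strong index is zero. For odd $d$ the index group is trivial. For even $d\geq4$ the index is the top Chern number, which vanishes because $P$ does not depend on the third momentum.

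By Theorem 1.2, $P$ is joined to $0$. The function $\theta$ is continuous for the seminorms (1.1), by Hölder's inequality. It therefore takes every value between $0$ and $k$ along the path. ∎

## A Functional calculus in the Sobolev algebra

*Proof of Lemma 2.1.* We may complexify and absorb the matrix indices into $\mathfrak h$. Put $b=1-h^2/4$ and $q=15/16$. Then $\|b\|\leq q$, and $a:=b-\frac34$ is a continuous path in $\mathscr S$. The binomial series gives
$${\rm sgn}(h)=\frac h2\sum_{m\geq0}c_mb^m,\qquad0<c_m\leq1.$$
Each $a_m:=b^m-(3/4)^m$ is a continuous path in $\mathscr S$. It therefore suffices to prove, uniformly in $t$, that
$$\|a_m\|_{N,p}\leq C\,m^Cq^m, \tag{A.1}$$
with $C$ depending on $N$ and $p$.

We have $a_m=\sum_{i<m}(3/4)^{m-1-i}b^ia$. Taking the Hilbert–Schmidt norm of the column at $0$ gives
$$\big(\mathbb E\,\|a_m(v,0)\|_{\rm HS}^{2p}\big)^{1/2p}\leq m\,q^{m-1}\|a\|_{0,2p}. \tag{A.2}$$

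Let $\alpha\neq0$ be a multi-index. By the Leibniz rule, $\nabla^\alpha a_m$ is a sum of at most $m^{|\alpha|}$ products. Each contains $j$ factors $\nabla^\beta a$ with $\beta\neq0$, where $1\leq j\leq|\alpha|$, and all its other factors equal $b$. Summing over diagonals shows that
$$\|\nabla^\beta a\|_{L^{2j}(\tau)}\leq\|a\|_{|\beta|,2j}.$$
The noncommutative Hölder inequality then yields $\|\nabla^\alpha a_m\|_{L^2(\tau)}\leq C_\alpha m^{|\alpha|}q^m$. Together with (A.2), this gives, for every integer $L\geq1$,
$$\big(\mathbb E\,\|a_m(v,0)\|_{\rm HS}^2\big)^{1/2}\leq C_L\,m^Lq^m\langle v\rangle^{-L}. \tag{A.3}$$
Interpolating between (A.2) and (A.3), with $L$ large, proves (A.1). ∎

## B Primitives on a hyperfinite relation

We use the notation of Section 4.2. The vanishing statement below is due to Feldman and Moore [FM]. We include a proof because the form of the primitive matters.

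**Lemma B.1.** *Let $G$ be $\mathbb Z$, $\mathbb Z_2$ or $\mathbb R/\mathbb Z$, and let $k\geq2$. Every measurable $G$-valued $k$-cocycle $c$ has a measurable primitive $\beta$. Each value of $\beta$ is a finite integer combination of values of $c$, and the combination does not depend on $c$. In particular, Hamming continuous paths of cocycles have Hamming continuous primitives.*

*Proof.* On tuples of $\mathcal R_m$-equivalent points, define
$$(h_mf)(\omega_0,\dots,\omega_{i-1}):=f(b_m\omega_0,\omega_0,\dots,\omega_{i-1}).$$
On these tuples, $\delta h_m+h_m\delta$ is the identity in positive degrees.

Set $\beta_0=h_0c$. Suppose that $\beta_m$ is a primitive of $c$ on $\mathcal R_m$. On $\mathcal R_m$, the difference $h_{m+1}c-\beta_m$ is a cocycle of degree $k-1\geq1$. It therefore equals $\delta\eta_m$, where
$$\eta_m:=h_m(h_{m+1}c-\beta_m).$$
Extend $\eta_m$ by zero to the tuples of $\mathcal R_{m+1}$, and put
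$$\beta_{m+1}:=h_{m+1}c-\delta\eta_m.$$
This is a primitive of $c$ on $\mathcal R_{m+1}$ which extends $\beta_m$. The union of the $\beta_m$ is the required cochain $\beta$.

For the last assertion, fix $v_0,\dots,v_{k-1}\in\mathbb Z^d$. Outside a set of arbitrarily small measure, $\beta(T_{v_0}\omega,\dots,T_{v_{k-1}}\omega)$ depends only on the values $c(T_{w_0}\omega,\dots,T_{w_k}\omega)$ with all $w_i$ in a fixed finite set. Both sets can be chosen independently of $c$. Hamming continuity follows. ∎
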